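\documentclass[11pt,reqno]{article}

\usepackage[leqno]{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{times}
\usepackage{enumerate}
\usepackage{geometry}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{{\sc Definition}\rm}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{Near Duplicates and Orthogonal Vectors\\ with Limited Quantum Storage}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\begin{abstract}
\noindent
We study how much memory a quantum algorithm needs in order to beat Grover
search at deciding whether a list of $n$ items contains a related pair.
Ambainis's quantum walk solves every such problem on short items with $T$
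queries and $S$ qubits, where $T^2\cdot S\in\tilde O(n^2)$ and
$S\le n^{2/3}$. We prove that this tradeoff has the optimal exponent for two
standard decision problems. The lower bounds hold for all quantum algorithms,
with no assumption of symmetry, obliviousness or uniformity.
\begin{itemize}
\item For every $\epsilon>0$ there is a constant $c$ such that deciding
whether $n$ strings of $c\log n$ bits contain a \emph{near duplicate}, that
is, a pair that is close in Hamming distance, requires
$T^2\cdot S\ge n^{2-\epsilon}$. This holds on average, for uniform strings
with one planted correlated pair.
\item The same bound holds for \emph{Orthogonal Vectors} in dimension
$c\log n$. Thus the conjectured quantum time bound of $n^{1-\epsilon}$ for
this problem is true unconditionally for algorithms with $n^{o(1)}$ qubits,
although $O(n^{2/3})$ queries suffice with more memory.
\item Both bounds come from a method that needs only one output bit. It
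follows the radius on which the state of an algorithm stays bounded, as an
analytic function of the rate at which related pairs are planted.
\end{itemize}
\end{abstract}

\newpage
\setcounter{page}{1}
\section{Introduction}

Limited memory provably slows down many computations that have many outputs.
Far less is known when there is one output bit, because the standard argument
of Borodin and Cook~\cite{bc} measures progress by counting outputs. Beame,
Clifford and Machmouchi~\cite{bcm12} responded by evaluating one-bit
statistics, such as element distinctness ($ED$) and the parity of the number
of distinct elements, on every window of a long input. This restores the many
outputs and allows the statistics to be compared. The question behind their
comparison was which simple decision problem about a list of items can be
shown to be hard in small space.

That question has a sharp quantum form. Consider any problem that asks whether
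two of $n$ items satisfy a given relation. Grover search over the pairs uses
$O(n)$ queries and very little memory. Ambainis's walk~\cite{amb} uses
$O(n^{2/3})$ queries, but it stores $n^{2/3}$ items, and with $S$ qubits its
cost rises to $\tilde O(n/\sqrt S)$. It has remained open whether the memory
is necessary. Aaronson~\cite{aar21} lists the case of $ED$ among the open
problems of quantum query complexity.

We show that the memory is necessary for the approximate version of $ED$, in
which one asks for two strings that are close rather than equal, and for
Orthogonal Vectors ($OV$). For each problem and every $\epsilon>0$, items of
$O(\log n)$ bits suffice to force
\[
T^2\cdot S\ \ge\ n^{2-\epsilon}.
\]
This matches the walk, up to the factor $n^\epsilon$, over its whole range of
space bounds. To our knowledge it is the first tradeoff for a decision problem
that is tight in this sense and holds for unrestricted quantum algorithms.

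The result for $OV$ bears on fine-grained complexity. Aaronson, Chia, Lin,
Wang and Zhang~\cite{aclwz} give evidence, based on a quantum strong
exponential time hypothesis, that Grover search is nearly optimal for $OV$ and
for closest pair in high dimension. Query complexity alone cannot prove this,
since it is $O(n^{2/3})$. Our bound proves it for all algorithms that use
$n^{o(1)}$ qubits.

We fall short of two goals. First, the proof uses the noise in a near
duplicate, in Lemma~\ref{lem:two}, and so it does not cover exact $ED$.
Second, our time bounds are below $n$, as Grover search requires. They do not
give a polynomially superlinear lower bound for classical branching programs.

\paragraph{Related work}
For classical $ED$, the lower bounds of Ajtai~\cite{ajtai} and of Beame, Saks,
Sun and Vee~\cite{bssv} are slightly superlinear, and the randomized algorithm
of~\cite{bcm13} has $T^2\cdot S\in\tilde O(n^3)$. Yao~\cite{yao} proved a
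nearly quadratic tradeoff for comparison algorithms by an induction over time
scales. Our proof also climbs through time scales.

Most quantum tradeoffs concern many outputs, as in sorting~\cite{ksw,bhk} and
finding many collisions~\cite{hm}. Hao, Huang and Liu~\cite{hhl} proved a
tradeoff for a nested collision problem with a short output. Building on their
work, Gao, Ji and Xie~\cite{gjx} constructed a Boolean function whose quantum
advantage disappears in small space. These two results use a second oracle,
whose queries take the place of outputs. Closest to our statement is the work
of Magniez and Zur~\cite{mz}, who prove $T^2\cdot S\in\Omega(n^2\log n)$ for
the search version of exact $ED$. Their bound is restricted to label-symmetric
algorithms, which treat all item values as interchangeable.

Several of our ingredients are known. The planted input distribution is
Valiant's light bulb problem~\cite{val}. Studying an algorithm as a polynomial
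in the rate of collisions goes back to Aaronson and Shi~\cite{as}, and our
class inputs are noisy versions of Zhandry's small-range
distributions~\cite{zha12}. Our coefficient vectors are a variant of the
databases of his compressed oracle~\cite{zha19}. Paying a factor $2^S$ to
forget a quantum state, and then recovering that factor from a polynomial
inequality, appears in~\cite{aar05,ksw}. Sharp interpolation from the points
$1/m$ is developed in~\cite{cgv}; we prove the simple form that we need. The
reduction in Section~\ref{sec:ov} is of the kind used by Chen and
Williams~\cite{cw}.

\paragraph{Organization}
The rest of this section defines the problems and the model.
Section~\ref{sec:nd} proves the lower bound for near duplicates and then
recalls the matching algorithm. Section~\ref{sec:ov} transfers the lower bound
to $OV$. Appendix~\ref{sec:poly} proves an inequality for polynomials.

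\paragraph{Near Duplicates and Orthogonal Vectors}
Let $\Sigma=\{0,1\}^d$. An input is $x\in\Sigma^n$, and we call the indices
$a\in[n]$ \emph{sites}. The problem $ND_\delta$ asks whether there are sites
$a\ne b$ with $x_a$ and $x_b$ at Hamming distance at most $(1/2-\delta)d$. The
problem $OV$ asks whether some $x_a$ with $a\le n/2$ and some $x_b$ with
$b>n/2$ have inner product $0$ over the integers.

The \emph{$\eta$-planted distribution} chooses $x$ uniformly, chooses a random
pair $a<b$, and replaces $x_b$ by a copy of $x_a$ in which each bit is flipped
independently with probability $(1-\eta)/2$.

\paragraph{Quantum programs}
A \emph{program} of time $T$ and integer space $S\ge1$ has a memory
$\mathbb C^{2^S}$, an initial unit vector, and $T$ steps. Step $i$ is a map
\[
W_i(x)=\sum_{a\in[n]}W_{i,a}(x_a):\ \mathbb C^{2^S}\to
\mathbb C^{2^S}\otimes\mathcal E_i
\]
that is an isometry for every $x$. The register $\mathcal E_i$ is never used
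again and does not count as space. If $\psi(x)$ is the final state, the
program accepts with probability $\|\Pi\psi(x)\|^2$ for a fixed projector
$\Pi$. A query to a whole item, in superposition and followed by any quantum
channel, is a step of this form. So the model allows intermediate measurements
and arbitrary free computation between queries. Classical work bits count
towards $S$. By averaging, our bounds also allow free read-only randomness.

\paragraph{Functions on $\Sigma^n$}
Functions take values in Hilbert spaces. Let $\E_a$ average over $x_a$. A
function $g$ is the orthogonal sum of its components
$g_A=\prod_{a\in A}(\Id-\E_a)\prod_{a\notin A}\E_a\,g$. We call $g$
\emph{$K$-bounded} if $\|g(x)\|\le1$ for all $x$ and $g_A=0$ whenever $|A|>K$.
The state of a program after $K$ steps is $K$-bounded.

Let $\Delta_b^yg(x)$ be the change in $g(x)$ when $x_b$ is replaced by $y$.
For a tuple $B$ of $j$ distinct sites and $y\in\Sigma^j$, let
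$\Delta_B^y=\prod_i\Delta_{b_i}^{y_i}$. We write $F^{[t]}$ for the coefficient
of $s^t$ in a polynomial $F(s)$.

\section{Near Duplicates with Limited Storage}\label{sec:nd}

The lower bound comes first, followed by the algorithm that it matches.

\subsection{A general quantum lower bound for $ND_\delta$}

\begin{theorem}\label{thm:main}
Fix $0<\eta\le1/10$ and $c>0$. Let $n$ be sufficiently large and
$d\le c\log n$. The probabilities with which a program of time $T$ and space
$S$ accepts a uniform input and an $\eta$-planted input differ by at most
$T^2\cdot S\cdot n^{11\eta-2}$.
\end{theorem}

\begin{corollary}\label{cor:nd}
For every $\epsilon>0$ there are $\delta>0$ and $d\in O(\log n)$ such that,
for large $n$, any program computing $ND_\delta$ with error at most $1/3$ has
$T^2\cdot S\ge n^{2-\epsilon}$. It is enough that the error is at most $1/3$
on each of the two distributions in Theorem~\ref{thm:main}.
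\end{corollary}

\begin{proof}
Let $\eta=\min(\epsilon/12,1/10)$, $\delta=\eta/4$ and
$d=\lceil24\eta^{-2}\ln n\rceil$. By Hoeffding's inequality, except with
probability $1/n$ the answer is no on a uniform input and yes on a planted
input. So the difference in Theorem~\ref{thm:main} is at least $1/3-2/n$.
\end{proof}

The rest of this subsection proves Theorem~\ref{thm:main}. The letter $C$ and
the $O$ notation denote constants that depend only on $\eta$ and $c$, and $C$
may change from line to line.

We place the sites at random in $m$ classes and make the items in each class
noisy copies of a common string. Each pair is then related with probability
$1/m$. We encode the state of the program on such inputs as a polynomial in
$s=m^{-1/2}$, with coefficients in a Hilbert space that does not depend on
$m$. The advantage against one planted pair is determined by the coefficients
of order at most $2$. We will show that the polynomial has norm $e^{O(S)}$ on
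a complex disc of radius nearly $\sqrt S/T$, which makes these coefficients
small.

The proof is an induction that joins $n^\eta$ short programs into a long one.
There are two difficulties. The first is that each short program starts from a
state that depends on the input. Summing over a basis of the memory removes
this dependence at a cost of $2^S$. That cost is affordable for complex $s$,
because for real $s$ a program is an isometry, and a polynomial inequality
then turns a factor $e^{O(S)}$ in the bound into a factor $O(S)$ in each
derivative.

The second difficulty is that a short program may read again the items on
which its starting state depends. So we must multiply functions that depend on
the same items. Lemma~\ref{lem:product} shows that low-order coefficients of
states can be multiplied on a disc of radius nearly $\sqrt S/K$, where $K$ is
the number of steps so far. This radius does not depend on how well the
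earlier steps find related pairs, so losses do not accumulate from one scale
to the next.

We begin with the polynomial inequality, which is proved in
Appendix~\ref{sec:poly}. Call $s$ \emph{admissible} if $s=\pm m^{-1/2}$ for a
positive integer $m$.

\begin{lemma}\label{lem:poly}
Let $F$ be a polynomial with coefficients in a Hilbert space, and let $\rho>0$
and $H\ge1$. Suppose that
\begin{enumerate}[(a)]
\item $\|F(s)\|\le1$ for all $s\in[-\rho,\rho]$, or else this holds for all
admissible $s\in[-\rho,\rho]$ and $\rho^2\deg F\le1/10$; and
\item $\deg F\le H$, or else $\|F(s)\|\le e^H$ for all complex $s$ with
$|s|=\rho$.
\end{enumerate}
Then $\|F^{[j]}\|\le(CH/\rho)^j/j!$ for $1\le j\le H$.
\end{lemma}

\paragraph{Class inputs and their coefficients}
Let the \emph{noise} $\omega\in\Sigma^n$ have independent bits, each equal to
$1$ with probability $(1-\sqrt\eta)/2$. For admissible $s$, choose
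$z\in\Sigma^m$ and $h:[n]\to[m]$ uniformly. The \emph{class input} is
$x_a=z_{h(a)}\oplus\omega_a$. Let $L_s$ be the $L_2$ space of functions of
$(z,h,\omega)$. We regard functions of $x$ as elements of $L_s$. For a site
$a$ and a \emph{label} $i\in[m]$, put
\[
I_{ai}=\mathbf 1_{\{h(a)=i\}},\qquad Y_{ai}=I_{ai}-s^2 .
\]

\begin{definition}
A \emph{shape} $\sigma$ consists of a set $A$ of sites, a partition of $A$
into \emph{blocks}, and a number $r\ge0$ of \emph{free classes}. Its
\emph{classes} are its blocks and its free classes. We number them
$1,\dots,k$ and write $\sigma(a)$ for the class of $a\in A$. A \emph{kernel}
for $\sigma$ is a function $\varphi(z_1,\dots,z_k;\omega)$, with one variable
in $\Sigma$ for each class, that is symmetric in the variables of the free
classes and has mean zero in each of them. Let $\cH$ be the orthogonal sum,
over all shapes, of the $L_2$ spaces of kernels.
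\end{definition}

For admissible $s$, define a linear map $\Ev_s:\cH\to L_s$ by
\begin{equation}\label{eq:ev}
\Ev_s(\sigma,\varphi)=\frac{s^{k-|A|}}{\sqrt{r!}}
\sum_{\iota:[k]\to[m]\text{ injective}}
\varphi(z_{\iota(1)},\dots,z_{\iota(k)};\omega)
\prod_{a\in A}Y_{a,\iota(\sigma(a))}.
\end{equation}
Let $\gamma(s)$ be the operator on $\cH$ that multiplies each shape with $k$
classes by $\prod_{i<k}(1-is^2)$.

The following vectors describe functions that see related items only at a few
exceptional sites.

\begin{definition}
Let $U$ be a set of sites and $\sigma_0$ a shape whose sites lie in $U$. Let
$\varphi_0$ be a scalar kernel for $\sigma_0$ with $|\varphi_0|\le1$, and let
$g$ be a $K$-bounded function of the sites outside $U$. For each
$A'\subseteq[n]\setminus U$, form a shape $\sigma$ by adding the sites of $A'$
to $\sigma_0$ as singleton blocks, and give it the kernel
$\varphi_0\cdot g_{A'}\big((z_{\sigma(a)}\oplus\omega_a)_{a\in A'}\big)$. The
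sum over $A'$ is a \emph{$K$-elementary} vector. Its \emph{size} is the larger
of $|U|$ and the number of classes of $\sigma_0$.
\end{definition}

\begin{lemma}\label{lem:coef}
The map $\Ev_s$ is a contraction. For every $K$-bounded $\psi$ with $K\le n$
there are polynomials $\hat\psi(s)$ and $\check\psi(s)=\gamma(s)\hat\psi(s)$
over $\cH$, of degree at most $7K$ and supported on shapes with at most $2K$
classes, such that:
\begin{enumerate}[(a)]
\item $\psi=\Ev_s\hat\psi(s)$ and $\check\psi(s)=\Ev_s^\dagger\psi$ for all
admissible $s$ with $m\ge2K$;
\item each of $\hat\psi^{[t]}$ and $\check\psi^{[t]}$ is a linear combination
of $K$-elementary vectors of size at most $4t$, whose coefficients have total
absolute value $n^{O(t)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each site $a$ take an auxiliary space with orthonormal basis
$1,e_{a1},\dots,e_{am}$. Let $M$ send $1$ to $1$ and $e_{ai}$ to $Y_{ai}/s$ at
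every site, and let it act as the identity on functions of $(z,\omega)$. The
functions $Y_{ai}/s$ are the projections of an orthonormal basis of $L_2([m])$
onto the mean-zero functions, so $MM^\dagger=\Id$.

Replacing $Y_{ai}$ by $s\,e_{ai}$ in \eqref{eq:ev} gives a map $\Ev'$ with
$\Ev_s=M\,\Ev'$. Counting labelings shows that
$(\Ev')^\dagger\Ev'=\gamma(s)$, so $\Ev_s$ is a contraction. The range of
$\Ev'$ consists of all vectors that are invariant under permutations of the
labels. To see this, decompose such a vector into components in the variables
$z_i$ to which no site points. Since $M^\dagger\psi$ is invariant,
$\psi=\Ev_s\hat\psi$ with $\hat\psi=\gamma^{-1}\Ev_s^\dagger\psi$ on the
shapes with $k\le m$.

We now compute $\hat\psi$. Regard $\psi$ as a function of $v=x\oplus\omega$.
Let $u$ be the uniform measure on $\Sigma$ and
$\xi=\frac1m\sum_i\delta_{z_i}$. Averaging over $h$ shows that the kernel of
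$\hat\psi$ at $\sigma$ is $s^{|A|-k}/\sqrt{r!}$ times the following. Integrate
$v_a$ against $\delta_{z_{\sigma(a)}}-\xi$ for $a\in A$ and against $\xi$ for
$a\notin A$. Then average over $z_{k+1},\dots,z_m$, and subtract the mean in
each free variable.

Substitute $\xi=u+s^2\sum_i(\delta_{z_i}-u)$ and expand. Let $J$ be the set of
sites that take the second term; each of them chooses a label $i$. A term
vanishes unless $|A\cup J|\le K$, every free label is chosen, and no label
above $k$ is chosen exactly once. Suppose that $l$ labels above $k$ are
chosen, so that $r+2l\le|J|$, and that $\sigma$ has $b$ blocks. After summing
over the names of those $l$ labels, the term depends on $m$ only through the
factor
\begin{equation}\label{eq:power}
s^{(|A|-b)+(2|J|-r-2l)}\prod_{i<l}\big(1-(k+i)s^2\big).
\end{equation}
So $\hat\psi$ is a polynomial of degree at most $3K$, supported on
$k\le2K$. This proves (a) and the degree bounds.

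By \eqref{eq:power}, a term contributes to order $t$ only if
$(|A|-b)+|J|\le t$. Let $U$ consist of $J$, the sites in blocks of size at
least $2$, and the sites whose singleton class is chosen by a site of $J$.
Then $|U|\le2t$ and $r\le t$. There are $n^{O(t)}$ choices for $U$ and for
everything that happens on it.

Fix these choices, and expand the measures on $U$ into the $n^{O(t)}$ point
masses for $x_U$. The set $A'=A\setminus U$ is arbitrary. Its sites are
integrated against $\delta_{z_{\sigma(a)}}-u$, and the other sites outside $U$
against $u$. This gives $g_{A'}$, where $g$ is $\psi$ with $x_U$ fixed.

We therefore have an elementary vector, except for the scalar that multiplies
$s^t$ in \eqref{eq:power}, or in its product with $\gamma$. That scalar is a
polynomial in $|A'|$ of degree at most $t$. It is a combination of the numbers
$\binom{|A'|}{i}$, $i\le t$, with coefficients $n^{O(t)}$. Write
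$\binom{|A'|}{i}$ as a sum over $i$ sites of $A'$, and move those sites into
$U$ in the same way. This proves (b).
\end{proof}

\paragraph{Joint sensitivity of two functions}
For a $K$-bounded $g$ define
\[
\Inf_j(x)=\sum_{B}\E_y\|\Delta_B^yg(x)\|^2,
\]
where $B$ ranges over ordered tuples of $j$ distinct sites and $y$ is uniform.
By orthogonality of the components, $\E_x\Inf_j(x)\le(2K)^j$, and $\Inf_j=0$
for $j>K$. We also need a tail bound.

\begin{lemma}\label{lem:tail}
For $1\le j\le K$ and $H\ge j\log n$, we have
$\Inf_j(x)\le(CKH^2/j^2)^j$ for all but an $e^{-H}$ fraction of $x$.
\end{lemma}

\begin{proof}
Let $G_p=\sum_A(1-p)^{|A|}g_A$. For fixed $x$ consider the vector polynomial
\[
F_x(s)=s^j\big(\Delta_B^yG_{s^2}(x)\big)_{B,y},
\]
indexed by unordered $j$-sets $B$ and by uniform $y$. Then
$\|F_x^{[j]}\|^2=\Inf_j(x)/j!$.

Let $p=s^2\in[0,1]$. Obtain $x'$ from $x$ by resampling each site outside $B$
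with probability $p$. Then
$\Delta_B^yG_p(x)=(1-p)^j\,\E\,\Delta_B^yg(x')$. Fix a replacement value for
every site, and apply Bessel's inequality on the $p$-biased cube that records
which sites are replaced. Averaging over the replacement values gives
\[
\sum_B\big(p(1-p)\big)^j\,\E_y\big\|\E\,\Delta_B^yg(x')\big\|^2\le1 .
\]
Hence $\|F_x(s)\|\le1$ on $[-1,1]$.

On the circle $|s|=\sqrt{j/K}$ the $L_2$ norm of $G_{s^2}$ is at most $e^j$,
so $\E_x\|F_x(s)\|^2\le(4e^2n)^j$. For all but an $e^{-H}$ fraction of $x$,
the mean square of $F_x$ on this circle is therefore $e^{O(H)}$. For such $x$,
$\|F_x\|\le e^{O(H)}$ on the circle of half the radius.
Lemma~\ref{lem:poly} gives $\Inf_j(x)/j!\le(CH^2K/j)^j/j!^2$, which implies
the claim.
\end{proof}

The next lemma is the only place where the noise matters. Without noise, two
functions could both be very sensitive to the same rare values. We use the
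Bonami inequality~\cite{od}: if $\mathsf T$ averages a function $\varphi$ on a
Boolean cube over noise with correlation $\sqrt\eta$, then
$\|\mathsf T\varphi\|_2\le\|\varphi\|_{1+\eta}$.

\begin{lemma}\label{lem:two}
Let $g_1,g_2$ be $K$-bounded and let $\tilde K=Kn^{2\eta}$. Let
$Z_1\in\Sigma^{j_1}$ and $Z_2\in\Sigma^{j_2}$ each be uniform, with any joint
distribution. Let $x$ be uniform, with $x$, $\omega$ and $(Z_1,Z_2)$
independent. Fix a partial matching of size $i_0$ between $[j_1]$ and $[j_2]$.
Then
\[
\sum_{B_1,B_2}\E\Big[\big\|\Delta_{B_1}^{Z_1\oplus\omega_{B_1}}g_1(x)\big\|^2\,
\big\|\Delta_{B_2}^{Z_2\oplus\omega_{B_2}}g_2(x)\big\|^2\Big]
\le\tilde K^{\,j_1+j_2-i_0},
\]
where $B_1,B_2$ range over ordered tuples of $j_1$ and $j_2$ distinct sites
that agree at matched indices.
\end{lemma}

\begin{proof}
We may assume $j_1,j_2\le K$. Split the sum according to the full matching of
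indices at which $B_1$ and $B_2$ agree. There are at most
$2^{j_1+j_2}K^{i-i_0}$ such matchings of size $i$. Fix one, and let $A$ be the
tuple of common sites.

The remaining sites of $B_1$ and $B_2$ are disjoint, so their noises are
independent. Average over these noises, then drop the disjointness, and apply
Cauchy--Schwarz. The result is at most $\sqrt{Q_1Q_2}$, where $Q_1$ and $Q_2$
are the values of
\[
Q=\sum_A\E_{x,y}\|\mathsf T\varphi_{A,x,y}\|_2^2,\qquad
\varphi_{A,x,y}(y')=\sum_{B'}\|\Delta_A^y\Delta_{B'}^{y'}g(x)\|^2,
\]
for $(g,j)=(g_1,j_1-i)$ and $(g_2,j_2-i)$. Here $B'$ ranges over $j$-tuples
disjoint from $A$, and $y$ is uniform.

Since $0\le\varphi\le4^{i+j}n^j$, the Bonami inequality gives
\[
\|\mathsf T\varphi\|_2^2\le(4^{i+j}n^j)^{2\eta}\,\|\varphi\|_1
\max(1,\|\varphi\|_1).
\]
Now $\|\varphi\|_1$ is at most $4^i$ times the largest $\Inf_j(x')$ over
inputs $x'$ that differ from $x$ at no more than $i$ sites. There are
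$n^{O(i)}$ such inputs. Apply Lemma~\ref{lem:tail} with $H=C(i+j)\log n$, for
a large $C$, and take a union bound. The values of $x$ for which it fails
contribute at most $1$ to $Q$. For the others,
$\|\varphi\|_1\le K^j(C\log^2n)^{i+j}$.

Finally, $\sum_A\E_{x,y}\|\varphi\|_1=\E\,\Inf_{i+j}\le(2K)^{i+j}$. Thus
$Q\le K^{i+2j}n^{2\eta j}(C\log^2n)^{i+j}$. Summing over the matchings bounds
the total by $(Kn^\eta)^{j_1+j_2-i_0}(C\log n)^{j_1+j_2}$. The claim follows
because $j_1+j_2\le2(j_1+j_2-i_0)$.
\end{proof}

\paragraph{Multiplying elementary vectors}
For Hilbert spaces $\mathcal F$ and $\mathcal E$, let $f\cdot e\in\mathcal F$
denote the partial inner product of $f\in\mathcal F\otimes\mathcal E$ with
$e\in\mathcal E$. It satisfies $\|f\cdot e\|\le\|f\|\|e\|$.

\begin{lemma}\label{lem:product}
Let $S\le K\le n$. Let $\Phi_1,\Phi_2$ be $K$-elementary vectors of size at
most $t\in O(K)$, with values in $\mathcal F\otimes\mathcal E$ and
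$\mathcal E$ respectively. There is a Laurent polynomial $w(s)$ over $\cH$, of
degree $O(K)$, such that
$\Ev_sw(s)=(\Ev_s\Phi_1)\cdot(\Ev_s\Phi_2)$ for admissible $s$, and
\[
\|w(s)\|\le e^S\,n^{O(t+1)}\qquad\text{for all complex $s$ with }
n^{-2}\le|s|\le\frac{\sqrt S}{Kn^{3\eta}}.
\]
\end{lemma}

\begin{proof}
At a cost of $n^{O(t)}$, and after doubling $t$, we may assume that both
vectors have the same set $U$. To add a site to $U$, split according to
whether it lies in $A'$, and expand its value into point masses. Let $g_1,g_2$
be the two functions. Call a class \emph{exceptional} if it comes from one of
the two shapes $\sigma_0$, or is merged below with such a class. Write
$\lambda=s^2$.

\medskip\noindent\emph{The expansion.}
We rewrite the product in five steps.
\begin{enumerate}
\item Multiply the two sums \eqref{eq:ev}. Group the terms according to which
classes of the first factor have the same label as which classes of the
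second, and merge those classes. The merged classes are labeled injectively.

\item At each site $a$ that occurs in both factors, use
\begin{equation}\label{eq:site}
Y_{ai}Y_{ai'}=\mathbf 1_{\{i=i'\}}I_{ai}-\lambda Y_{ai}-\lambda Y_{ai'}
-\lambda^2 .
\end{equation}
If $a\notin U$ takes the first term, then its two singleton classes were
merged with each other. Split the kernel into its mean over the variable of
that class and a remainder. If we take the mean, call $a$ \emph{contracted}.

\item Sum over the labels of the contracted sites. For a set $X$ of contracted
sites, let $v(X)$ indicate that $h$ is injective on $X$ and avoids the labels
of all classes of uncontracted sites and all free classes. The sum equals $v$
of the set of all contracted sites. By M\"obius inversion it is
$\sum_J\chi_J$, over sets $J$ of contracted sites, where
$\chi_J=\sum_{X\subseteq J}(-1)^{|J\setminus X|}v(X)$.

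The number $\chi_J$ depends only on the pattern of coincidences of $h$ on $J$,
and $|\chi_J|\le2^{|J|}$. It vanishes if the label of some site of $J$
coincides with nothing else. So we can write $\chi_J$ as a combination of
products $\prod_{a\in J}I_{a,i(a)}$. In each product, every site of $J$ joins
an existing class, or a new class with at least two sites of $J$. The new
classes are labeled injectively along with the old.

\item Replace every remaining $I_{ai}$ by $Y_{ai}+\lambda$, and expand.

We call each factor $Y_{ai}$ or $I_{ai}$ an \emph{incidence} between a site
and a class. The first term of \eqref{eq:site} has one incidence, the other
terms have two, and contracted sites outside $J$ have none. Every incidence is
now either \emph{kept}, as a factor $Y_{ai}$, or \emph{dropped}, leaving a
factor $\lambda$. A site has at most one kept incidence.

\item For each class with no kept incidence, split the kernel into a mean-zero
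part and a mean. In the first case the class is free. In the second we
\emph{sum out} its label. Summing out $l$ classes in the presence of $k$
others gives the factor $\lambda^{-l}\prod_{i<l}(1-(k+i)\lambda)$.
\end{enumerate}
After symmetrizing in the free variables, each term is $\Ev_s$ of a kernel
times a Laurent polynomial in $s$. This defines $w(s)$. Every term has $O(K)$
sites and classes, so the degree is $O(K)$.

\medskip\noindent\emph{The power of $s$.}
Call a class \emph{trivial} if it is not exceptional, has exactly one
incidence, and that incidence is kept. A site outside $U$ is a \emph{defect}
if it has an incidence in a nontrivial class. For a given term, define the
following numbers.
\begin{itemize}
\item $p_1$ counts the defects that lie in output blocks of size at least $2$,
and $p_2$ counts the other defects. Put $\alpha=p_1/2+p_2$ and
$\bar p=p_1+p_2+t+1$. Then $\bar p\in O(K)$, and there are $O(\bar p)$
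nontrivial classes.
\item $r$ counts the free classes of the output, and $e$ is the number of its
sites minus the number of its blocks.
\item In each class whose incidences are all dropped, set aside the first one,
if there is any. Then $\ell$ counts all the other dropped incidences.
\end{itemize}
Each dropped incidence contributes $s^2$, and each class that is summed out
contributes $s^{-2}$. Matching the normalization in \eqref{eq:ev} contributes
$s^{e-r}\sqrt{r!}$. Only exceptional classes can have no incidence, and the
normalizations of $\Phi_1$ and $\Phi_2$ contribute $s^{-O(t)}$. So the power
of $s$ is within $O(t)$ of
\[
N=e+r+2\ell .
\]
We claim that
\begin{equation}\label{eq:charge}
N\ge\alpha-O(t)
\end{equation}
for every nonzero term. Let each defect counted by $p_1$ charge $1/2$ to its
block. Let every other defect charge $1$ to a nontrivial class in which it has
an incidence. Consider a nontrivial class with $\kappa$ kept and $\nu$ dropped
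incidences that is not exceptional. There are four cases.
\[
\begin{array}{l|c|c}
 &\text{contribution to }N&\text{charge at most}\\\hline
\kappa\ge2&\kappa-1+2\nu&\kappa/2+\nu\\
\kappa=1,\ \nu\ge1&2\nu&1+\nu\\
\text{free},\ \nu\ge1&2\nu-1&\nu\\
\text{summed out},\ \nu\ge2&2\nu-2&\nu
\end{array}
\]
A class with a single incidence cannot be summed out in a nonzero term. Such a
class comes from only one factor or is a remainder from step 2, and in both
cases the kernel has mean zero in its variable. In every row the contribution
covers the charge. An exceptional class falls short by at most $1$. This
proves \eqref{eq:charge}.

\medskip\noindent\emph{Summing over the sites that are not defects.}
Fix the defects, and all choices made at them, at $U$, and at the nontrivial
classes. Every other site is, independently of the rest, in one of five
states. It is absent from both factors, present in the first only, present in
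the second only, present in both with the remainder kept, or contracted and
outside $J$. These are exactly the five terms obtained by decomposing a
product of two functions of one variable into its mean and its mean-zero part.

Let $G_1,G_2$ be obtained from $g_1,g_2$ as follows. At a defect $a$ that is
absent from the factor, apply $\E_a$. At a defect that is present, apply
$\Id-\E_a$ and set $x_a$ to $\omega_a$ plus the variable of its class. The sum
over the other sites then places the component $(G_1\cdot G_2)_{A'}$ on the
shape with additional singleton blocks $A'$.

This component is multiplied by the two kernels $\varphi_0$, by $\chi_J$, and
by $O(\bar p)$ factors $1-i\lambda$ with $i\in O(K)$. Together these have
absolute value at most $C^{\bar p}$. It is then averaged or centered in some
class variables and symmetrized, which does not increase its norm. By
Parseval's identity we may therefore measure it by the $L_2$ norm of
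$G_1\cdot G_2$, with $x$ and all class variables uniform.

\medskip\noindent\emph{Summing over the positions of the defects.}
List the defects as an ordered $p_1$-tuple $P_1$ and an ordered $p_2$-tuple
$P_2$. A \emph{type} records all the choices above, referring to defects only
by their indices in these tuples. Fix a type. Let $P'$ be the part of $P_2$
with a kept incidence, of length $p'$, and $P''$ the rest, of length $p''$.
Every site of $P''$ is present in both factors. We claim that
\begin{equation}\label{eq:fixedtype}
\sum_{P_1,P'}\E\Big\|\sum_{P''}G_1\cdot G_2\Big\|^2
\le C^{\bar p}\,\tilde K^{\,p_1+p'+2p''}.
\end{equation}
To prove it, take $x$ uniform on all sites outside $U$, including the defects.
With $\zeta$ a fresh uniform variable, $\E_a$ equals
$\Id+\E_\zeta\Delta_a^{\zeta\oplus\omega_a}$. Applying $\Id-\E_a$ and
evaluating at $y$ equals
$\Delta_a^y-\E_\zeta\Delta_a^{\zeta\oplus\omega_a}$. Expand into $C^{\bar p}$
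terms and move the averages outside the square.

In each term, each function carries at most one difference at each defect, and
exactly one if the defect is present in it. Different differences of one
function use independent variables. Apply Cauchy--Schwarz to the sum over
$P''$, which gives each function its own copy of $P''$. What remains is a sum
of the form in Lemma~\ref{lem:two}, where the matched indices are the sites of
$P_1$ and $P'$ at which both functions carry a difference. Here
$j_1+j_2-i_0=p_1+p'+2p''$, so \eqref{eq:fixedtype} follows.

An output shape has $O(K)$ sites, so it arises from at most $(CK)^{p'}$ tuples
$P'$. Moving the sum over $P'$ inside the norm therefore raises the right side
of \eqref{eq:fixedtype} to at most $C^{\bar p}\tilde K^{2\alpha}$.

\medskip\noindent\emph{Summing over types.}
Fix $p_1,p_2,e,r,\ell$. The blocks of size at least $2$ can be read from the
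output shape, and they determine $P_1$ as a set. Different choices of these
blocks therefore give orthogonal vectors. The squared norm is $1/p_1!$ times a
sum over ordered tuples $P_1$ and over at most $2^{\bar p}\bar p^{\,e}$
patterns of blocks.

Given such a pattern, the rest of the type has at most
$n^{O(t)}C^{\bar p}\bar p^{\,\ell}$ possibilities. There are $O(1)$ options
for each defect and each class, $n^{O(t)}$ for $U$ and the exceptional
classes, and $O(\bar p)$ for each of the $\ell$ counted incidences. We sum
over these by the triangle inequality, and divide by $p_2!$ because $P_2$ is
ordered.

Using $\sqrt{r!}\le(C\bar p)^{r/2}$ and $|s|\ge n^{-2}$, this part of $w(s)$
has norm at most
\[
n^{O(t)}C^{\bar p}\,|s|^{N}\,\bar p^{\,e/2+\ell+r/2}\,
\frac{\tilde K^{\alpha}}{\sqrt{p_1!}\;p_2!}
=n^{O(t)}C^{\bar p}\,\big(|s|\sqrt{\bar p}\,\big)^{N}\,
\frac{\tilde K^{\alpha}}{\sqrt{p_1!}\;p_2!}.
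\]
We have $|s|\sqrt{\bar p}\le1$, because $S\le K$ and $\bar p\in O(K)$. Also
$\bar p^{\,\alpha}\le e^{2\bar p}\sqrt{p_1!}\,p_2!$ and
$|s|\tilde K\le\sqrt S\,n^{-\eta}$. By \eqref{eq:charge} the norm is at most
\[
n^{O(t)}C^{\bar p}\,\Big(\frac{S}{\bar p}\Big)^{\alpha/2}n^{-\eta\alpha}
\le e^S\,n^{O(t+1)}\,\big(Cn^{-\eta/2}\big)^{p_1+p_2}.
\]
The parameters $e,r,\ell$ are all $O(\bar p)$, so these bounds sum to
$e^Sn^{O(t+1)}$.
\end{proof}

\paragraph{From short programs to long programs}
Fix $S$. Call a pair $(L,\rho)$ \emph{good} if the final state $\psi$ of every
program of time at most $L$ and space $S$ satisfies
\[
\|\check\psi^{[t]}\|\le\frac1{t!}\Big(\frac{S+t}{\rho}\Big)^t
\qquad\text{for all }t\ge0.
\]
Since $(S+t)^t/t!\le e^{S+t}$, this implies $\|\check\psi(s)\|\le2e^S$ for
$|s|\le\rho/6$.

\begin{lemma}\label{lem:step}
Let $K=qL$ for a positive integer $q$. Suppose that $S\le K\le n$ and
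$6n^{-2}\le\rho\le\sqrt S/(Kn^{3\eta})$. If $(L,\rho)$ is good, then so is
$\big(K,\ \rho/(Cq\log n)\big)$.
\end{lemma}

\begin{proof}
Cut the program into $q$ segments of $L$ steps, and let $\psi_i$ be the state
after $i$ segments. Fix an order $1\le t^*\le7K$, and put
$R=C(S+t^*)(\log n)/\rho$ for a large constant $C$.

We first study one segment. Let $V(x)$ be its isometry, acting as the identity
on the register $\mathcal E$ left by the earlier segments. Let $\Phi_1$ and
$\Phi_2$ be coefficients of $\check\psi_{i+1}$ and $\hat\psi_i$ respectively.
For admissible $s$ put
\[
F(s)=\langle\Ev_s\Phi_1,\ V\,\Ev_s\Phi_2\rangle .
\]
Since $V$ is an isometry and $\Ev_s$ is a contraction,
\begin{equation}\label{eq:real}
|F(s)|\le\|\Phi_1\|\,\|\Phi_2\| .
\end{equation}

Expand $\Phi_2=\sum_\beta|\beta\rangle\otimes\Phi_{2,\beta}$ in the $2^S$
basis states of the memory. The function $f_\beta=V|\beta\rangle$ is the final
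state of a program of time $L$ and space $S$. By Lemmas~\ref{lem:coef}(b)
and~\ref{lem:product}, there are Laurent polynomials $w_\beta$ with
$\Ev_sw_\beta(s)=(\Ev_s\Phi_1)\cdot(\Ev_s\Phi_{2,\beta})$. For $m\ge2K$ we get
\[
F(s)=\sum_\beta\langle\Ev_sw_\beta(s),f_\beta\rangle
=\sum_\beta\langle w_\beta(s),\check f_\beta(s)\rangle .
\]
Thus $F$ is a Laurent polynomial of degree $O(K)$. By \eqref{eq:real} it is
bounded along a sequence tending to $0$, so it is a polynomial.

Suppose that $\Phi_1$ and $\Phi_2$ both have order at most $t^*$. On the
circle $|s|=\rho/6$, Lemma~\ref{lem:product} and the goodness of $(L,\rho)$
give
\[
|F(s)|\le2^S\cdot e^Sn^{O(t^*)}\cdot2e^S\le e^{O((S+t^*)\log n)}.
\]
Also $\rho^2\deg F\le1/10$. Let $M_1,M_2\ge1$ be upper bounds on $\|\Phi_1\|$
and $\|\Phi_2\|$. Lemma~\ref{lem:poly}, applied to $F/(M_1M_2)$, gives
\begin{equation}\label{eq:Fj}
|F^{[j]}|\le M_1M_2\,R^j/j!\qquad(0\le j\le t^*).
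\end{equation}
The case $j=0$ is the limit of \eqref{eq:real}.

We now prove by induction on $i$ that
\[
\|\check\psi_i^{[t]}\|\le(2iR)^t/t!\qquad(0\le t\le t^*).
\]
The state $\psi_0$ is constant, so the claim holds for $i=0$.

Assume it for $i$. For $k\le2K$ and $2j\le t^*$, the coefficient of $s^{2j}$
in $\prod_{l<k}(1-ls^2)^{-1}$ is at most
$\binom{k+j}{j}k^j\le(CK^2)^j/j!$. This is at most $R^{2j}/(2j)!$, because the
bound on $\rho$ gives $R\ge K\sqrt{t^*}\log n$. Since
$\hat\psi_i=\gamma^{-1}\check\psi_i$, it follows that
\[
\|\hat\psi_i^{[u]}\|\le\big((2i+1)R\big)^u/u!\qquad(0\le u\le t^*).
\]
The right side is at least $1$, because $R\ge t^*$.

Let $\Phi_1=\check\psi_{i+1}^{[t]}$. If $\|\Phi_1\|\le1$ there is nothing to
prove. Otherwise let $F_u$ be the polynomial $F$ for
$\Phi_2=\hat\psi_i^{[u]}$. By Lemma~\ref{lem:coef}(a),
\[
\langle\Phi_1,\check\psi_{i+1}(s)\rangle
=\langle\Ev_s\Phi_1,V\psi_i\rangle=\sum_us^uF_u(s)
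\]
for infinitely many $s$, and hence as polynomials. Comparing coefficients of
$s^t$ and using \eqref{eq:Fj},
\[
\|\Phi_1\|^2\le\|\Phi_1\|\sum_{u\le t}\frac{((2i+1)R)^u}{u!}\,
\frac{R^{t-u}}{(t-u)!}=\|\Phi_1\|\,\frac{((2i+2)R)^t}{t!}.
\]
This completes the induction. Taking $i=q$ and $t=t^*$ proves the lemma, since
coefficients of order above $7K$ vanish and the one of order $0$ has norm at
most $1$.
\end{proof}

\paragraph{Putting the Pieces Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $T\le n^{1-\eta}/2$, since otherwise the bound exceeds $1$.
Suppose first that $S\le T$.

For a program of time at most $S$, the polynomial $\check\psi$ has degree at
most $7S$. Its norm is at most $1$ at every admissible $s$ with
$|s|\le1/(10\sqrt S)$. Lemma~\ref{lem:poly} gives
$\|\check\psi^{[t]}\|\le(CS^{3/2})^t/t!$. So $(S,1/(C\sqrt S))$ is good. This
step makes no use of the space bound.

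Put $q=\lceil n^\eta\rceil$, and define
\[
L_i=Sq^i,\qquad \rho_i=\frac1{\sqrt S\,q\,n^{3\eta}\,(Cq\log n)^i},
\]
with $C$ the constant of Lemma~\ref{lem:step}. Let $i^*$ be the least index
with $L_{i^*}\ge T$. Then $i^*\in O(1)$ and $L_{i^*}\le qT\le n$. Moreover
\[
\frac1{\rho_{i^*}}\le\frac{T}{\sqrt S}\,n^{5\eta}\log^{O(1)}n\le n^2/6 .
\]
The pair $(L_0,\rho_0)$ is good, and $\rho_i\le\sqrt S/(qL_in^{3\eta})$ for
every $i$. By Lemma~\ref{lem:step}, $(L_{i^*},\rho_{i^*})$ is good.

Let $\psi$ be the final state of our program. On the class input it accepts
with probability
\[
\langle\psi,\Pi\psi\rangle=\langle\hat\psi(s),\Pi\check\psi(s)\rangle .
\]
The polynomials $\hat\psi$ and $\check\psi$ agree to first order, and their
second coefficients differ by $O(T^2)$ in norm. So the coefficient of $s^2$ in
this probability has absolute value
\[
O\big(S^2/\rho_{i^*}^2+T^2\big)\le T^2S\,n^{10\eta}\log^{O(1)}n .
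\]

We can also compute this coefficient directly, by letting $m\to\infty$ with
$n$ fixed. If $h$ is injective, the class input is uniform. With probability
$\binom n2/m+O(m^{-2})$ exactly one pair of sites shares a class, and then the
input is $\eta$-planted. All other cases have probability $O(m^{-2})$. So the
coefficient of $s^2=1/m$ is $\binom n2$ times the difference between the two
acceptance probabilities. This proves the theorem for $S\le T$.

If $S>T$, run the same argument with $T$ in place of $S$. Then $i^*=0$, so the
space bound is not needed.
\end{proof}

\subsection{A matching algorithm}

The upper bound is due to Ambainis~\cite{amb}. We recall it in the form given
by Magniez, Nayak, Roland and Santha~\cite{mnrs}, which allows any number of
related pairs.

\begin{theorem}[\cite{amb,mnrs}]\label{thm:upper}
Let $d\in O(\log n)$ and $\log^3n\le S\le n^{2/3}$. Each of $ND_\delta$ and
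$OV$ has a bounded-error program of space $S$ with
$T^2\cdot S\in\tilde O(n^2)$.
\end{theorem}

\begin{proof}
Walk on the $r$-element sets of sites, storing their items, and mark a set if
it contains a related pair. Setting up costs $r$ queries, an update costs
$O(1)$, and checking a set costs none. The spectral gap is $\Omega(1/r)$. On a
yes instance, an $\Omega(r^2/n^2)$ fraction of the sets is marked. The search
algorithm of~\cite{mnrs} therefore uses $O(r+(n/r)\sqrt r)$ queries and
$O(r\log n+\log^2n)$ qubits. Take $r\in\Theta(S/\log n)$.
\end{proof}

\section{Orthogonal Vectors Needs Memory to Beat Grover Search}\label{sec:ov}

We encode each item separately, so that a planted pair becomes orthogonal with
probability at least $n^{-\eta}$. Theorem~\ref{thm:main} bounds small
advantages as well as large ones, so this probability is enough.

\begin{theorem}\label{thm:ov}
For every $\epsilon>0$ there is a constant $c$ such that, for large $n$, any
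program computing $OV$ on $n$ vectors of dimension $c\log n$ with error at
most $1/3$ has $T^2\cdot S\ge n^{2-\epsilon}$.
\end{theorem}

\begin{proof}
Let $\eta=\min(\epsilon/13,1/10)$, and choose a constant $b$ with
$7(1-\eta)^b\le\eta$. Put $B=\lceil3\cdot2^b\ln n\rceil$ and $d=bB$. Cut each
$y\in\{0,1\}^d$ into $B$ pieces of $b$ bits. Let $u(y)$ be the concatenation
of the indicator vectors, in $\{0,1\}^{2^b}$, of these pieces. Its dimension
is $2^bB\in O(\log n)$, and we pad it with zeros to dimension $c\log n$.

Given $x$, form the $OV$ instance with $u(x_a)$ at sites $a\le n/2$ and
$u(\bar x_a)$ at the other sites, where $\bar y$ is the complement of $y$. Two
vectors from opposite halves are orthogonal exactly when the two items are not
complementary on any piece. Each vector depends on one item, so a program for
$OV$ gives a program on $x$ with the same time and space.

If $x$ is uniform, an orthogonal pair exists with probability at most
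$n^2(1-2^{-b})^B\le1/n$. If $x$ is $\eta$-planted, the planted pair lies in
opposite halves with probability at least $1/2$. It is then orthogonal with
probability
\[
\Big(1-\Big(\frac{1-\eta}2\Big)^b\Big)^B\ge n^{-7(1-\eta)^b}\ge n^{-\eta}.
\]

Repeat the program $O(\log n)$ times and take the majority, so that its error
is at most $1/n$. This takes time $O(T\log n)$ and space $S+O(\log\log n)$.
The two acceptance probabilities now differ by at least $n^{-\eta}/3$.
Theorem~\ref{thm:main} gives
$T^2\cdot S\ge n^{2-12\eta}/\log^{O(1)}n\ge n^{2-\epsilon}$.
\end{proof}

In particular, no algorithm with $n^{o(1)}$ qubits solves $OV$ in time
$O(n^{1-\epsilon})$, for a fixed $\epsilon>0$, in all dimensions $c\log n$.
Any algorithm that makes $\tilde O(n^{2/3})$ queries in all these dimensions
needs $n^{2/3-\epsilon}$ qubits once $c$ is large enough.

\appendix
\newpage

\section{Proof of Lemma~\ref{lem:poly}}\label{sec:poly}

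We use three classical inequalities~\cite{be}. If a real polynomial $g$ has
degree at most $D$ and $|g|\le M$ on $[-1,1]$, then
\begin{align*}
|g'(u)|&\le DM/\sqrt{1-u^2}\quad\text{for }|u|<1 &&\text{(Bernstein)},\\
|g(u)|&\le4^DM\quad\text{for }|u|\le2 &&\text{(Chebyshev)},\\
|g^{[j]}|&\le MD^j/j! &&\text{(V.~Markov)}.
\end{align*}

Truncate $F$ at degree $D=\min(\deg F,\lceil2H\rceil)$. If anything is
removed, then the bound $e^H$ in (b) holds, and by Cauchy's estimate the
removed part has norm at most $e^H2^{-D}\le1$ for $|s|\le\rho/2$. Take the
real part of the inner product of the truncation with a unit vector, and
substitute $s=\rho u/2$. This gives a real polynomial $f(u)$ of degree at most
$D$. It satisfies $|f|\le2$ at the points of $[-1,1]$ covered by (a). It
suffices to show that $|f^{[j]}|\le4(5D)^j/j!$ for $1\le j\le D$.

If (a) covers the whole interval, this follows from V.~Markov's inequality.
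Otherwise let $g(u)=f(u)(1-u^2)^D$, and let $M$ be the maximum of $|g|$ on
$[-1,1]$. On $[-1/2,1/2]$ we have $|f|\le(4/3)^DM$, so $|f|\le(16/3)^DM$ on
$[-1,1]$ by Chebyshev's inequality. Hence the maximum of $|g|$ is attained at
a point $u^*$ with $1-(u^*)^2>1/8$.

For $0<|s|\le\rho/2$, the admissible point with the same sign and
$m=\lceil s^{-2}\rceil$ lies between $0$ and $s$, within $|s|^3/2$ of $s$. So
there is a point between $0$ and $u^*$, within $\rho^2/8$ of $u^*$, at which
$|g|\le2$. (If $u^*=0$, use continuity.) Between these two points, Bernstein's
inequality gives $|g'|\le9DM$. Thus $M\le2+9D\rho^2M/8\le2+M/2$, and so
$M\le4$.

By V.~Markov's inequality, $|g^{[j]}|\le4(3D)^j/j!$. For $2i\le D$, the
coefficient of $u^{2i}$ in $(1-u^2)^{-D}$ is
$\binom{D+i-1}{i}\le(2D)^{2i}/(2i)!$. Multiplying the two series gives
$|f^{[j]}|\le4(5D)^j/j!$, as required. \qed

\end{document}
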